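\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ex}{ex}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PR}{\mathbb{R}\mathrm{P}^2}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\d}{\mathrm{d}}

\title{Every link is the defect set of a minimiser of a subquadratic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

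\begin{abstract}
We study minimising $p$-harmonic maps into the real projective plane, with $1<p<2$, as a model for nematic liquid crystals. We prove that every knot or link occurs as the singular set of a global minimiser, in any smooth three-dimensional domain and with smooth, orientable boundary data. This holds for all minimisers and for an open set of data. We also show that, when $p$ is close to $1$, radial anchoring on a ball already produces a line defect.
\end{abstract}

\section{Introduction}

In a nematic liquid crystal, elongated molecules share a preferred axis, which varies from point to point. The axis is undefined on a set of defects. Among these are the disclination lines, around which it turns by half a revolution. Disclination lines can close up, and in the laboratory they have been tied into knots and links with the help of colloidal particles~\cite{Tkalec}. We ask whether such configurations can be ground states in a sample as simple as a ball, with no inclusions.

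The preferred axis is described by a map into the real projective plane $\PR$, which we regard as the set of matrices $\Q=\n\otimes\n-\mathbf{I}/3$ with $\n\in\Sph^2$. A disclination line has infinite Dirichlet energy. Ball and Bedford~\cite{BB} therefore proposed energies with subquadratic growth, the simplest being
\begin{equation}\label{Ip}
 I_p(\Q):=\frac1p\int_\Omega|\nabla\Q|^p,\qquad 1<p<2.
\end{equation}
This functional is also a limit of Landau--de Gennes energies~\cite{CMS}. Let $\Omega\subseteq\R^3$ be a bounded, smooth domain, and let $\Q_0$ minimise~\eqref{Ip} in $W^{1,p}(\Omega,\PR)$ subject to $\Q=\Q_{\mathrm{bd}}$ on $\partial\Omega$. By~\cite{HL,Luckhaus}, $\Q_0$ is of class $C^{1,\alpha}$ away from the closed set
\[
 S(\Q_0):=\Big\{x\in\Omega\colon \liminf_{r\to0}r^{p-3}\int_{B_r(x)}|\nabla\Q_0|^p>0\Big\}.
\]
Let $\Sigma(\Q_0)\subseteq S(\Q_0)$ be the set of points near which $\Q_0$ is not orientable, that is, has no lifting $\n$ of class $W^{1,p}$. Canevari and Orlandi~\cite{CO} proved that $\Sigma(\Q_0)$ has dimension one near each of its points, and that $S(\Q_0)$ is locally finite away from $\Sigma(\Q_0)$. Quantitative bounds and rectifiability can be found in~\cite{NVV,Vedovato}. These results leave open which shapes $\Sigma(\Q_0)$ can take. Our main result shows that minimality places no restriction on its knot type. By a \emph{link} we mean a non-empty, finite union of disjoint, smoothly embedded circles.

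\begin{theorem}\label{th:main}
Let $1<p<2$, and let $\LL$ be a link contained in a ball $B\subseteq\Omega$. There exists a smooth, orientable datum $\Q_{\mathrm{bd}}\colon\partial\Omega\to\PR$ such that every minimiser $\Q_0$ has the following properties:
\begin{enumerate}[label=(\roman*)]
 \item there is a homeomorphism of $\overline\Omega$, equal to the identity near $\partial\Omega$, that maps $\LL$ onto $S(\Q_0)$;
 \item $S(\Q_0)=\Sigma(\Q_0)$.
\end{enumerate}
The same is true for every datum in a $C^1$-neighbourhood of $\Q_{\mathrm{bd}}$.
\end{theorem}

Thus the defect set is exactly a tame copy of $\LL$, with no further lines, no junctions and no point defects. The datum is orientable, so there are competitors with no line defects at all; the link is selected by the energy. The theorem describes $S(\Q_0)$ up to an ambient homeomorphism, and we make no claim about its differentiability.

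The data in Theorem~\ref{th:main} vary on small scales, and the link lies close to $\partial\Omega$. However, line defects are not peculiar to such data.

\begin{theorem}\label{th:ring}
Let $\Omega$ be the unit ball and $\Q_{\mathrm{bd}}(x)=x\otimes x-\mathbf{I}/3$. There exists $p_0>1$ such that, for $1<p<p_0$, every minimiser satisfies $\Sigma(\Q_0)\neq\emptyset$. In particular, the radial hedgehog is not a minimiser.
\end{theorem}

Theorem~\ref{th:main} contrasts with what is known for nearly quadratic energies. In the small elastic constant limit of the Landau--de Gennes model~\cite{Canevari}, and in the limit $p\nearrow2$ of~\eqref{Ip}~\cite{BVV}, the line defects are made of straight segments. Knotted nematic textures were constructed in~\cite{MA,BA}, but they are not shown to minimise an energy. Solutions with prescribed knots are known for other equations, notably steady Euler flows~\cite{EP}, and point singularities of planar $p$-harmonic maps were prescribed in~\cite{CH}. The closest precedents for minimisers are the examples of Hardt and Lin~\cite{HL86} and Almgren and Lieb~\cite{AL}, in which concentrated boundary data force \emph{point} singularities near the boundary. We borrow that idea. To our knowledge, knotted singular sets had not been obtained for global minimisers in a ball.

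To prove Theorem~\ref{th:main}, we draw a diagram of $\LL$ on $\partial\Omega$ and let the datum vary across a thin ``wall'' that follows it. A wall of width $\delta$ holds a disclination line at height $\delta$. Crossings are produced by giving very different widths to the two strands. The main difficulty is to exclude any other defect. Energy estimates only control most cross-sections of the wall, whereas a single uncontrolled place could change the knot type. We overcome this by a Liouville theorem (Theorem~\ref{th:wall}): for a suitable straight wall, there is exactly one local minimiser in the half-space.

Section~\ref{sect:prelim} collects compactness results and a flatness criterion for the singular set. Section~\ref{sect:wall} is devoted to the Liouville theorem. In Section~\ref{sect:knots} we prove Theorem~\ref{th:main}, for the whole class of energy densities considered in~\cite{CO}. Theorem~\ref{th:ring} is proved in Section~\ref{sect:ring}.

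\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Compactness and flatness of minimisers}\label{sect:prelim}

We fix $1<p<2$. Let $\NN\subseteq\R^5$ be the copy of $\PR$ in the space of traceless symmetric matrices, rescaled so that $\Sph^2\to\NN$ is a local isometry. The group $\mathrm{SO}(3)$ acts on $\R^5$ by linear isometries, and transitively on $\NN$. We fix a point $e\in\NN$ and write
\[
 E(u;A):=\int_A|\nabla u|^p,\qquad \Theta_r(u,x):=r^{p-3}E(u;B_r(x)).
\]
Balls are always intersected with the domain of $u$. A map $u\in W^{1,p}_\loc(\overline D,\NN)$ is a \emph{local minimiser} if $E(u;B)\leq E(w;B)$ for each ball $B$ and each $\NN$-valued map $w$ that agrees with $u$ outside $B$ and on $\partial D$. A sequence $(u_j)$ is \emph{almost minimising} if, instead, $E(u_j;B)\leq(1+\kappa_j)E(w;B)+\kappa_j$, where $\kappa_j\to0$ uniformly for $B$ in a bounded region. We identify planar maps $v(z)$ with maps $V(z,y)=v(z)$ on $\R^2\times\R$; this identification preserves local minimality.

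As in~\cite{CO}, we consider $I_\phi(u):=\int_\Omega\phi(|\nabla u|)$, where
\begin{equation}\label{H}\tag{H}
 \begin{gathered}
 \phi\in C^1[0,+\infty)\cap C^2(0,+\infty),\quad \phi(0)=\phi'(0)=0,\quad \phi''>0,\\
 t\phi'(t)-p\phi(t)\ \text{is bounded.}
 \end{gathered}
\end{equation}
Up to a constant factor, $\phi(t)=t^p+\mathrm{O}(1)$ \cite[Section~3]{CO}. Hence minimisers of $I_\phi$ satisfy $E(u;B)\leq E(w;B)+C|B|$, and their blow-ups are almost minimising.

Comparison with homogeneous extensions shows that a local minimiser satisfies
\begin{equation}\label{mono}
 \frac{\d}{\d r}\Theta_r(u,x)\geq\frac p2\,r^{p-3}\int_{\partial B_r(x)}|\nabla u|^{p-2}|\partial_{\mathrm{rad}}u|^2 .
\end{equation}
This also holds at the vertex of a conical domain on whose boundary $u$ is constant, and for $\R^5$-valued minimisers. For minimisers of $I_\phi$, the function $\Theta_r+Cr^p$ is non-decreasing. In both cases $\Theta(u,x):=\lim_{r\to0}\Theta_r(u,x)$ is upper semicontinuous in $x$, and $S(u)=\{\Theta>0\}$. We use the following known results.
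\begin{enumerate}[label=(R\arabic*)]
 \item\label{R1} There are $\eps_0,r_0>0$ such that, if $u$ minimises $I_\phi$, $B_r(x)\subseteq\Omega$, $r\leq r_0$ and $\Theta_r(u,x)\leq\eps_0$, then $S(u)\cap B_{r/2}(x)=\emptyset$. Moreover, $u$ is continuous off $S(u)$. For local minimisers of $E$ there is no restriction on $r$, and scale-invariant $C^{1,\alpha}$ bounds hold in $B_{r/2}(x)$ \cite{HL,Luckhaus}.
 \item\label{R2} A planar local minimiser has a discrete singular set~\cite{HL}, and is of class $W^{2,p}_\loc$ away from it \cite[Lemma~2]{GGK}.
 \item\label{R3} Local minimisers with smooth data are continuous in a neighbourhood of a smooth boundary, up to the boundary \cite[Section~5]{HL}.
\end{enumerate}
By~\ref{R1}, under strong convergence, interior limits of singular points are singular.

The next two lemmas are variants of results in~\cite{HKL,HL,Luckhaus}.

\begin{lemma}\label{lem:proj}
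There is a bounded, continuous function $\Lambda\colon\R^5\to[1,+\infty)$, with $\Lambda=1$ on $\NN$, that has the following property. Let $f\in W^{1,p}_\loc(\overline D,\R^5)$ be $\NN$-valued on $\partial D$ and outside a bounded set $A$. Then there is an $\NN$-valued map $\tilde f$, equal to $f$ on $\partial D$ and outside $A$, such that $E(\tilde f;A)\leq\int_A\Lambda(f)|\nabla f|^p$.
\end{lemma}

\begin{proof}
We first compose $f$ with the $1$-Lipschitz projection onto the convex hull of $\NN$. The leading eigenvector defines a retraction $\Pi$ onto $\NN$, outside a cone $X$ of codimension two. It satisfies $|D\Pi|\leq C/\dist(\cdot,X)$, and $D\Pi$ has operator norm $1$ on $\NN$. Let $\zeta$ be a cut-off function, equal to $0$ near $\NN$ and to $1$ near $X$, and set $\Pi_a(Q):=\Pi(Q-\zeta(Q)a)$. Since $p<2$, the average of $|D\Pi_a(Q)|^p$ over $a$ in a small ball is bounded uniformly in $Q$. Near $\NN$ it equals $|D\Pi(Q)|^p$. As in \cite[Theorem~6.2]{HL}, Fubini's theorem provides an $a$ for which $\tilde f:=\Pi_a\circ f$ has the required properties.
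\end{proof}

Suppose that $u$ is a local minimiser and that $u=G$ on $\partial D$, with $G\in W^{1,p}_\loc(\overline D,\R^5)$. Applying Lemma~\ref{lem:proj} to $u+\chi(G-u)$, for cut-off functions $\chi$, and filling the hole, we obtain
\begin{equation}\label{cacc}
 E(u;B_r)\leq Cr^{-p}\int_{B_{2r}}|u-G|^p+CE(G;B_{2r}).
\end{equation}
For almost minimising sequences, the same holds with an additional term $C\kappa_j$.

\begin{lemma}\label{lem:comp}
Let $u_j=G_j$ on $\partial D$. The following statements hold up to subsequences, with strong convergence in $W^{1,p}_\loc(\overline D)$, and they can be localised to any ball.
\begin{enumerate}[label=(\roman*)]
 \item If $(u_j)$ is almost minimising and $G_j\to G$, then $u_j$ converges to a local minimiser with trace $G$.
 \item Suppose that the $u_j$ are local minimisers, $\lambda_j\to+\infty$, $\lambda_j(G_j-e)\to0$, and $\lambda_j(u_j-e)$ is bounded in $L^p_\loc$. Then $\lambda_j(u_j-e)$ converges to a map with zero trace that minimises $E$ locally among $\R^5$-valued maps.
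\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), set $\lambda_j:=1$. Let $f_j:=\lambda_j(u_j-e)$ and $F_j:=\lambda_j(G_j-e)\to F$. By~\eqref{cacc} we may assume that $f_j\rightharpoonup f$ and $|\nabla f_j|^p\,\d x\rightharpoonup\nu$. Take a ball $B$ with $\nu(\partial B)=0$, and a competitor $w$ for $f$ that agrees with $f$ near and outside $\partial B$. In case (i), $e+w$ is $\NN$-valued. Set
\[
 w_j:=\chi(w+F_j-F)+(1-\chi)f_j,
\]
where $\chi$ passes from $1$ to $0$ in a thin shell $A$ along $\partial B$. We apply Lemma~\ref{lem:proj} to $e+w_j/\lambda_j$. On $B\setminus A$, we have $\nabla w_j\to\nabla w$ in $L^p$ and $\Lambda(e+w_j/\lambda_j)\to1$ in measure. On $A$, we have $w+F_j-F-f_j\to0$ in $L^p$. Therefore
\[
 \limsup_{j\to+\infty}E(f_j;B)\leq E(w;B)+C\nu(\overline A).
\]
Shrinking $A$ proves that $f$ is minimising. The choice $w=f$ gives strong convergence.
\end{proof}

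We write $T(u):=|\nabla u|^p\,\mathbf{I}-p|\nabla u|^{p-2}\nabla u^{\mathsf T}\nabla u$ for the stress tensor. It is divergence-free when $u$ is a local minimiser. The following lemma is essentially contained in \cite[Section~5]{HL}.

\begin{lemma}\label{lem:const}
A local minimiser in $\{x_3>0\}$ with constant trace is constant.
\end{lemma}

\begin{proof}
By~\eqref{cacc}, $\Theta_r(u,0)$ is bounded. By~\eqref{mono} and Lemma~\ref{lem:comp}, a blow-down $w$ of $u$ is a $0$-homogeneous local minimiser with $\Theta(w,0)=\sup_r\Theta_r(u,0)$. Extend $w$ to $\R^3$ by its constant trace. Let $X(x):=\zeta(|x|)e_3$, where $\zeta\geq0$ is non-increasing and has compact support. The forward flow of $X$ maps the half-space into itself, so it produces competitors. Since $\partial_{\mathrm{rad}}w=0$, we get
\[
 0\leq\int T(w):\nabla X=\int|\nabla w|^p\,\zeta'(|x|)\,\frac{x_3}{|x|}.
\]
Hence $w$ is constant, and so is $u$.
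\end{proof}

A \emph{half-vortex} is a map obtained from the line field $\pm(\cos\frac\theta2,\sin\frac\theta2,0)$ by isometries of $\R^3$ and of $\NN$. Here $(r,\theta,y)$ are cylindrical coordinates. Let $\Theta_*$ be the density of a half-vortex on its axis.

\begin{lemma}\label{lem:cones}
A non-constant, $0$-homogeneous, planar local minimiser is a half-vortex. If $w$ is a $0$-homogeneous local minimiser on $\R^3$ with a singular point $x\neq0$, then $\Theta(w,0)\geq\Theta_*$, and equality holds only if $w$ is a half-vortex.
\end{lemma}

\begin{proof}
By~\ref{R2}, a planar map as in the statement restricts to a closed geodesic on the circle. Thus it is $\pm\n$ with $\n=(\cos\frac{k\theta}2,\sin\frac{k\theta}2,0)$ and $k\geq1$. Consider the variation $\cos(\tau f)\n+\sin(\tau f)e_3$, where $f=\psi(r)$ if $k$ is even and $f=\psi(r)\cos\frac\theta2$ if $k$ is odd. The second variation is a positive multiple of
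\[
 \int_0^{+\infty}\big(\psi'^2-c_k\,r^{-2}\psi^2\big)r^{3-p}\,\d r,\qquad c_k:=\lfloor k^2/4\rfloor .
\]
For $k\geq2$, the number $c_k\geq1$ exceeds the sharp Hardy constant $(2-p)^2/4$. Hence $k=1$.

A blow-up of $w$ at $x$ is invariant along $x$, so it is a half-vortex. By~\eqref{mono}, $\Theta_*=\Theta(w,x)\leq\Theta(w,0)$. In case of equality, $w$ is homogeneous about $x$ as well, and hence is planar.
\end{proof}

Let $\ex(x,r)$ be the minimum of $r^{-3}\int_{B_r(x)}|u-V|^p$ over half-vortices $V$ whose axis contains $x$. We say that a set $S$ is \emph{$\eta$-close} to a line $\ell$ in $B_r(x)$ if $S\cap B_r(x)$ lies within distance $\eta r$ of $\ell$, and $\ell\cap B_r(x)$ lies within distance $\eta r$ of $S$. The next argument follows the one given by Hardt and Lin~\cite{HL90} for harmonic maps $B^4\to\Sph^2$.

\begin{prop}\label{prop:flat}
For each $\eta\in(0,1/100)$ there is $\tau>0$ with the following property. Let $u$ minimise $I_\phi$, let $B_r(x)\subseteq\Omega$ with $r\leq\tau$, and suppose that $r^{-3}\int_{B_r(x)}|u-V|^p\leq\tau$ for a half-vortex $V$ with axis $\ell\ni x$. Then:
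\begin{enumerate}[label=(\roman*)]
 \item $S(u)$ is $\eta$-close to $\ell$ in $B_{r/2}(x)$;
 \item if $x'\in S(u)\cap B_{r/8}(x)$ and $s\leq r/4$, then $S(u)$ is $\eta$-close in $B_s(x')$ to a line through $x'$, and $x'\in\Sigma(u)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z:=\{\Theta\geq\Theta_*\}$, which is a closed subset of $S(u)$. Points of $S(u)\setminus Z$ are isolated in $S(u)$, because otherwise a blow-up would contradict Lemma~\ref{lem:cones}. So $S(u)\setminus Z$ is countable.

\emph{Step 1.} There is $\tau_1>0$ such that, under the assumptions with $\tau=\tau_1$, both $S(u)$ and $Z$ are $\eta$-close to $\ell$ in $B_{r/2}(x)$, and $u$ has no $W^{1,p}$-lifting in $B_r(x)$. Indeed, as $\tau\to0$, the rescaled maps converge strongly to a half-vortex. By~\ref{R1}, their singular points approach the axis. By the theorems of Fubini and Egorov, along a subsequence, the convergence is uniform on a positive-measure family of small circles around any given segment of the axis. The maps are non-contractible on these circles, which excludes a lifting. Moreover, each disc bounded by one of the circles contains a singular point. Uncountably many of these discs are disjoint, so some of them meet $Z$.

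\emph{Step 2.} If $\tau$ is small enough, then $\ex(x',s)\leq\tau_1$ for all $x'\in Z\cap B_{r/4}(x)$ and $s\leq r/2$. Suppose that this fails along a sequence with $\tau_j\to0$. The points $x_j'$ approach the axis at scale $r_j$, so $\Theta_{r_j/2}(u_j,x_j')\to\Theta_*$. Also, there are radii $s_j=\mathrm{o}(r_j)$ with $\ex(x_j',s_j)=\tau_1$. We blow up at $x_j'$ by the factor $s_j$. By monotonicity, and because $x_j'\in Z$, the limit $w$ satisfies $\Theta_s(w,0)=\Theta_*$ for all $s$. Hence $w$ is homogeneous. By Step~1, it has a singular point other than the origin. By Lemma~\ref{lem:cones} it is a half-vortex, which contradicts $\ex(x_j',s_j)=\tau_1$.

\emph{Step 3.} Let $x''\in S(u)\cap B_{r/8}(x)$, let $x'$ be a closest point of $Z$, and let $s:=|x''-x'|$. By Step~1, $s\leq\eta r$. If $s>0$, we can apply Step~1 in $B_{4s}(x')$, thanks to Step~2. This gives $\dist(x'',Z)\leq4\eta s<s$, which is absurd. So $x''\in Z$, and Steps~1 and~2 imply~(ii).
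\end{proof}

\section{A boundary datum that pins a single line}\label{sect:wall}

Let $P:=\{z=(s,h)\in\R^2\colon h>0\}$ and $a:=(0,1)$. This section is devoted to the following result.

\begin{theorem}\label{th:wall}
There exist a map $v\colon\overline P\to\NN$ and a number $k>(3-p)/p$ with the following properties.
\begin{enumerate}[label=(\roman*)]
 \item $v$ is a local minimiser with finite energy, $S(v)=\{a\}$, and $v\in C^1(\overline P\setminus\{a\})$.
 \item As $|z|\to+\infty$, we have $v(z)\to e$ and $\nabla v(z)\to0$. Moreover,
 \[
  \int_{P\cap\{\rho<|z|<2\rho\}}\big(|v-e|^p+\rho^p|\nabla v|^p\big)=\mathrm{O}(\rho^{2-pk})\qquad\text{as }\rho\to+\infty.
 \]
 \item $V(z,y):=v(z)$ is the only local minimiser in $P\times\R$ that has the same trace as $V$.
\end{enumerate}
\end{theorem}

No condition at infinity is imposed in (iii). The proof relies on a decay estimate and on a unique continuation property. For a map $f$ defined on a cylinder $D\times\R$, let $[f]_\rho^p$ be the supremum over $y_0$ of the average of $|f|^p$ on the box
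\[
 A(\rho,y_0):=\{(z,y)\in D\times\R\colon\rho<|z|<2\rho,\ |y-y_0|<\rho\}.
\]
If $\rho[\nabla f]_\rho=\mathrm{O}(\rho^{-k})$, the energy of $f$ in such a box is $\mathrm{O}(\rho^{3-p-pk})$. This explains the threshold $(3-p)/p$.

\begin{lemma}\label{lem:decay}
There is $k_0=k_0(p)>(3-p)/p$ with the following property. Let $D\subseteq\R^2$ be a smooth domain that coincides, outside a disc, with a sector $\Gamma$ of vertex $0$ and opening $\omega\in[\pi,3.2]$. Let $U$ be a local minimiser in $D\times\R$ with the same trace as $G$, and let $0<k<k_0$. Suppose that $[U-e]_\rho\to0$ and $[G-e]_\rho+\rho[\nabla G]_\rho=\mathrm{O}(\rho^{-k})$ as $\rho\to+\infty$. Then
\[
 [U-e]_\rho+\rho[\nabla U]_\rho=\mathrm{O}(\rho^{-k}).
\]
\end{lemma}

\begin{lemma}\label{lem:ucp}
Let $v$, $v'$ be local minimisers with finite energy in a domain $D\subseteq\R^2$. Suppose that they coincide outside a set $F\subsetneq D$ that is closed in $\R^2$. Then $v=v'$.
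\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
The function
\[
 q(b):=\Big(\frac{2-p+b}{p}\Big)^2+0.39\,p-b^2
\]
is concave, and $q(0)>0$. By convexity, $(3/p-1)^2\geq\frac14+\frac34(2-p)$, so $q(1)\geq0.75-0.36\,p>0$. Hence $q>0$ on $[0,b_0]$ for some $b_0>1$. We set $k_0:=(b_0+2-p)/p$.

\emph{Step 1: blow-up.} By~\eqref{cacc}, it suffices to bound $\mu(\rho):=\sup_{\rho'\geq\rho}[U-e]_{\rho'}$. Suppose that $\rho^k\mu(\rho)$ is unbounded. Fix $\rho_0$ so large that $D=\Gamma$ for $|z|\geq\rho_0$. There are $\rho_j\to+\infty$ such that
\[
 \rho_j^k\mu(\rho_j)\to+\infty,\qquad \rho^k\mu(\rho)\leq2\rho_j^k\mu(\rho_j)\quad\text{for }\rho_0\leq\rho\leq\rho_j .
\]
Let $\lambda_j:=1/\mu(\rho_j)\to+\infty$. Choose $r_j\geq\rho_j$ and $y_j$ so that the average of $|\lambda_j(U-e)|^p$ on $A(r_j,y_j)$ is at least $1/2$, and set
\[
 f_j(z,y):=\lambda_j\big(U(r_jz,\,y_j+r_jy)-e\big).
\]
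Then $[f_j]_t\leq2\max(1,t^{-k})$ for $t\geq\rho_0/r_j$. The corresponding boundary data tend to zero, because $\lambda_jr_j^{-k}\to0$. By Lemma~\ref{lem:comp}(ii) and~\eqref{cacc}, a subsequence converges away from the edge $\{z=0\}$ to a map $f\not\equiv0$. This map vanishes on the sides of $\Gamma\times\R$ and satisfies
\begin{equation}\label{limf}
 \Div(|\nabla f|^{p-2}\nabla f)=0,\qquad [f]_t+t[\nabla f]_t\leq C\max(1,t^{-k})\quad\text{for all }t>0.
\end{equation}

\emph{Step 2: the edge is removable.} Write $r=|z|$ and
\[
 I(b):=\sup_{y_0}\int_{\{r<1,\ |y-y_0|<1\}}r^b|\nabla f|^p .
\]
Since $k<k_0$, \eqref{limf} gives $I(b_0)<+\infty$. Fix $\vartheta\in(0,1)$ so small that, for all $b\in[0,b_0]$ and $b':=\max(b-\vartheta,0)$,
\[
 \beta^2:=\Big(\frac{2-p+b'}p\Big)^2+0.39\,p>b^2 .
\]
We claim that $I(b)<+\infty$ implies $I(b')<+\infty$.

For $t\in(0,1)$, let $w(r):=r^{b'}\min(1,r/t)^{b-b'}$, so that $b'w\leq rw'\leq bw$. Let $\|\cdot\|$ be the norm of $L^p(w\,\d x)$, and let $\zeta$ be a cut-off function, equal to $1$ on $\{r<1,\,|y-y_0|<1\}$. The norms $\|\zeta\nabla f\|$ and $\|\zeta f/r\|$ are finite, by $I(b)<+\infty$ and Poincar\'e's inequality on arcs. Hence we may test~\eqref{limf} with $w\zeta^pf$; cutting off near the edge produces errors that tend to zero. By H\"older's inequality,
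\begin{equation}\label{wcacc}
 \|\zeta\nabla f\|\leq b\,\|\zeta f/r\|+p\,\|f\nabla\zeta\| .
\end{equation}
Let $F:=\zeta f$. Since $(r^{2-p}w)'\geq(2-p+b')r^{1-p}w$, integration by parts in $r$ gives the first of the inequalities
\[
 \frac{2-p+b'}{p}\,\|F/r\|\leq\|\partial_rF\|,\qquad \frac{2p^{1/p}}{\omega}\,\|F/r\|\leq\|r^{-1}\partial_\theta F\| .
\]
The second follows by integrating $|F(\theta)|^p\leq\theta^{p-1}\int_0^{\omega/2}|\partial_\theta F|^p$ over $(0,\omega/2)$, and arguing likewise on $(\omega/2,\omega)$. Note that $4p^{2/p}/\omega^2\geq0.39\,p$. The reverse Minkowski inequality in $L^{p/2}$ now yields
\[
 \beta\,\|F/r\|\leq\big(\|\partial_rF\|^2+\|r^{-1}\partial_\theta F\|^2\big)^{1/2}\leq\|\nabla F\|\leq\|\zeta\nabla f\|+\|f\nabla\zeta\| .
\]
As $\beta>b$, this and~\eqref{wcacc} imply $\|\zeta\nabla f\|\leq C\|f\nabla\zeta\|$. By Poincar\'e's inequality on arcs, and since $b'+p\geq b$, we have $\|f\nabla\zeta\|^p\leq C(I(b)+1)$. These constants do not depend on $t$ or $y_0$. Letting $t\to0$ proves the claim. After finitely many steps, we obtain $I(0)<+\infty$.

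\emph{Step 3: conclusion.} Now $f\in W^{1,p}_\loc(\overline\Gamma\times\R,\R^5)$ has zero trace, and by convexity it is a local minimiser. By~\eqref{limf} and Step~2, $\int_{B_R}|f|^p\leq CR^3$ for $R\geq1$. So $\Theta_R(f,0)$ is bounded, by Caccioppoli's inequality. Then~\eqref{mono} gives
\[
 X_R:=\int_{B_{2R}\setminus B_R}|\nabla f|^{p-2}|\partial_{\mathrm{rad}}f|^2=\mathrm{o}(R^{3-p})\qquad\text{as }R\to+\infty.
\]
We test the equation with $f$ times a radial cut-off. Since $p/(p-1)\geq2$, we find
\[
 E(f;B_R)\leq\frac CR\int_{B_{2R}\setminus B_R}|\nabla f|^{p-2}|\partial_{\mathrm{rad}}f|\,|f|
 \leq\frac CR\,X_R^{1-1/p}R^{3/p}=\mathrm{o}(R^{3-p}).
\]
By monotonicity $f\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ucp}]
Let $W:=\{z\in D\setminus S(v)\colon\nabla v(z)\neq0\}$. On $W$, the map $v$ solves an analytic elliptic system, so it is real-analytic~\cite{Morrey}. By Lemma~\ref{lem:cones} and~\ref{R1}, blow-ups at a singular point converge to half-vortices, in $C^1$ away from the origin. Thus each singular point has a punctured neighbourhood contained in $W$.

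We claim that no connected component $W_0$ of $W$ is contained in $F$. Suppose that one is. Let $T_0$ be equal to $T(v)$ on $W_0$ and to zero on $\R^2\setminus W_0$. Near a singular point, $T_0$ coincides with $T(v)$ or with $0$, so it is divergence-free there. On $D\setminus S(v)$, we approximate $T_0$ by $\chi(|\nabla v|/t)T_0$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,+\infty)$. The divergence of this tensor is bounded by $Ct^{p-1}|\nabla^2v|$. By~\ref{R2}, it tends to zero in $L^1_\loc$ as $t\to0$. Since $T_0$ vanishes outside $F$, we conclude that $\Div T_0=0$ on all of $\R^2$. As $T_0$ is integrable, testing with cut-offs of the vector field $z$ gives
\[
 0=\int\operatorname{tr}T_0=(2-p)\int_{W_0}|\nabla v|^p,
\]
which is absurd.

So $v=v'$ on a non-empty open subset of each component $W_0$. The set $W_0\setminus S(v')$ is connected. In this set, consider the points near which $v=v'$. At a limit of such points we have $\nabla v'=\nabla v\neq0$, so both maps are analytic nearby, and hence they coincide nearby. Therefore $v=v'$ a.e.\ on $W$. The same holds on the analogous set $W'$ for $v'$. Outside $W\cup W'$, both gradients vanish a.e. Thus $\nabla(v-v')=0$, and the lemma follows.
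\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wall}]
We minimise in a domain slightly larger than a half-plane, and then restrict the minimiser. Restriction as a way of gaining uniqueness goes back to Almgren and Lieb~\cite{AL}.

\emph{Step 1: construction of $v$.} Let $D:=\{h>\psi(s)\}$, where $\psi$ is smooth and concave, and $\psi(s)=-c|s|$ for $|s|\geq1$. We take $c>0$ so small that the opening of $D$ is at most $3.2$. Let $g\colon\partial D\to\NN$ be a smooth, non-contractible loop, equal to $e$ outside a bounded arc. By Lemma~\ref{lem:proj}, $g$ has extensions of finite energy. Let $v$ minimise $E(\cdot\,;D)$ among them. Poincar\'e's inequality on arcs gives $[V-e]_\rho^p\leq C\rho^{p-2}$. We fix $k\in((3-p)/p,\,k_0)$. Then Lemma~\ref{lem:decay} gives the integral estimate in~(ii), even on $D$.

The set $S(v)$ is not empty. Otherwise, $v$ would be continuous on $\overline D$, by~\ref{R3}. There are arbitrarily large arcs $\{|z|=R\}\cap D$ on which $v$ is uniformly close to $e$, so $g$ would be contractible.

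Pick a point of $S(v)$. By concavity, there is a line $h=\alpha s+b$, with $|\alpha|<c$, that lies strictly below this point and strictly above $\partial D$. For $\alpha'$ close to $\alpha$, the half-planes $\{h\geq\alpha's+b\}$ are contained in a closed set on which $\dist(z,\partial D)\geq c'(1+|z|)$, with $c'>0$. By~\ref{R1}, \ref{R2} and the finiteness of the energy, this set contains only finitely many singular points, and $|\nabla v|\leq C/|z|$ on it for large $|z|$. Choose $\alpha'$ so that $h-\alpha's$ takes distinct values at the singular points. By raising the line, we obtain a closed half-plane in $D$ that contains exactly one singular point, in its interior. After a similarity, this half-plane is $\overline P$ and the point is $a$. Properties (i) and (ii) follow.

Let $m:=E(v;P)$. If $w\colon P\to\NN$ has the same trace as $v$ and $E(w;P)\leq m$, then extending $w$ by $v$ gives another minimiser in $D$. By Lemma~\ref{lem:ucp}, $w=v$. In other words,
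\begin{equation}\label{unique}
 E(w;P)\geq m\quad\text{whenever $w=v$ on $\partial P$, with equality only for $w=v$.}
\end{equation}

\emph{Step 2: decay of a local minimiser.} Let $U$ be a local minimiser in $P\times\R$ with the trace of $V$. As $\rho\to+\infty$, the maps $V(\rho z,y)$ tend to $e$ in $W^{1,p}_\loc$. By Lemmas~\ref{lem:comp} and~\ref{lem:const}, the maps $U(\rho z,y_0+\rho y)$ tend to $e$ as well, uniformly in $y_0$. Thus Lemma~\ref{lem:decay} applies, with $G=V$. Set
\[
 \sigma:=pk+p-3>0,\qquad \ell(z):=1+|z|,\qquad Z_t:=\{(z,y)\colon t<|y|<t+\ell(z)\}.
\]
Each dyadic portion $Z_t\cap\{\rho<|z|<2\rho\}$, with $\rho\geq1$, is covered by a bounded number of boxes $A(\rho,y_0)$. Using~\eqref{cacc} for the region where $|z|$ is bounded, we deduce that
\begin{equation}\label{horn}
 \int_{Z_t\cap\{|z|>\rho\}}\big(|\nabla U|^p+|\nabla V|^p+\ell^{-p}|U-V|^p\big)\leq C(1+\rho)^{-\sigma}
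 \qquad\text{for all }t,\rho\geq0 .
\end{equation}
In particular, the function
\[
 J(y):=\int_P|\nabla U(z,y)|^p\,\d z-m
\]
is locally integrable; here $\nabla$ is the full gradient. By~\eqref{unique}, $J\geq0$, and $J(y)=0$ only if $U(\cdot,y)=v$.

\emph{Step 3: comparison.} Let
\[
 f_t:=V+\chi_t\,(U-V),\qquad \chi_t:=\min\big\{1,\ (|y|-t)_+/\ell(z)\big\}.
\]
Then $f_t=V$ for $|y|\leq t$, $f_t=U$ for $|y|\geq t+\ell(z)$, and $|\nabla\chi_t|\leq C/\ell$. To obtain a competitor, we cut off $f_t-U$ in the region $\rho<|z|<2\rho$ and apply Lemma~\ref{lem:proj}. By the decay estimates, the cut-off costs at most $C(1+t/\rho)\rho^{-\sigma}$. Letting $\rho\to+\infty$, we obtain
\begin{equation}\label{compare}
 \int_{-t}^tJ(y)\,\d y\leq\int_{Z_t}\big(\Lambda(f_t)|\nabla f_t|^p-|\nabla U|^p\big).
\end{equation}
By~\eqref{horn}, the right-hand side is bounded, so $J\in L^1(\R)$.

Consider the translates $U(z,y+t)$ as $t\to\pm\infty$. By Lemma~\ref{lem:comp}, they are precompact in $W^{1,p}_\loc$. Any limit has energy at most $m|I|$ on $P\times I$, for every interval $I$, so it equals $V$ by~\eqref{unique}. Hence, after translation, both $U$ and $f_t$ converge to $V$ strongly on bounded portions of the two components of $Z_t$. The remaining portions are uniformly small, by~\eqref{horn}. So the right-hand side of~\eqref{compare} tends to zero as $t\to+\infty$. Therefore $J\equiv0$ and $U=V$.
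\end{proof}

\section{Knotted singular sets of minimising $\phi$-harmonic maps}\label{sect:knots}

Theorem~\ref{th:main} is a special case of the next result. Assumption~\eqref{H} covers, for instance, the densities $\phi(t)=(t^2+b)^{p/2}-b^{p/2}$ with $b\geq0$.

\begin{theorem}\label{th:knots}
Assume~\eqref{H}, and let $\LL$ be a link contained in a ball in $\Omega$. There is a non-empty open set $\mathscr G\subseteq C^1(\partial\Omega,\NN)$ of orientable maps with the following property. If $u$ minimises $I_\phi$ with a boundary datum in $\mathscr G$, then $S(u)=\Sigma(u)$, and there is a homeomorphism of $\overline\Omega$, equal to the identity near $\partial\Omega$, that maps $\LL$ onto $S(u)$.
\end{theorem}

We begin by constructing the data, which depend on a small parameter $\eps>0$.

Draw a diagram of $\LL$ in a small disc of $\partial\Omega$. This is an immersion $c=c(t)$ of a finite union of circles, parametrised by arc length, with transverse double points. Each double point has an \emph{upper} and a \emph{lower} passage; ``upper'' means further inside $\Omega$. By adding curls, we arrange that each component has an even number of lower passages. Let $\Psi(t,s,h)$ be the point reached from $c(t)$ by moving a signed distance $s$ along the geodesic of $\partial\Omega$ normal to $c$, and then a distance $h$ along the inner normal. For small $|s|$ and $h$, $\Psi$ is a local diffeomorphism, and its differential is an isometry where $s=h=0$.

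Fix a smooth function $\chi(t)\in[0,1]$, equal to $0$ near the upper passages and to $1$ near the lower ones. Set
\[
 \delta(t):=\eps^{1+\chi(t)},\qquad K:=|\log\eps|,
\]
so that $|\delta'|\leq CK\delta$. We truncate the map $v$ of Theorem~\ref{th:wall}, by setting $v_\eps:=\Pi(e+\zeta(|z|/K)(v-e))$, where $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,+\infty)$. Then $v_\eps\to v$ uniformly, $\nabla v_\eps\to\nabla v$ in $L^p(P)$, and $\nabla v_\eps$ is uniformly bounded away from $a$.

Let $A_\eps\colon\R\to\mathrm{SO}(3)$ be the horizontal lift of the path $v_\eps(\cdot,0)$ that starts at the identity. Thus $A_\eps(s)e=v_\eps(s,0)$ and $|A_\eps'|\leq C$. For $s\leq-2K$ and for $s\geq2K$, the matrix $A_\eps(s)$ is constant and lies in the stabiliser $\mathcal O\simeq\mathrm{O}(2)$ of $e$.

We choose a $C^1$ field of rotations $M(t,s)$ as follows.
\begin{itemize}
 \item Outside fixed intervals around the lower passages, $M=M(t)\in\mathcal O$ and $|M'|\leq C$. Moreover, $M$ is constant near each upper passage.
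 \item On the interval around a lower passage, $M=R\,A_\eps(s^+/\eps)\,R'$. Here $R$ is the value of $M$ at the corresponding upper passage, $R'\in\mathcal O$ is a constant, and $s^+$ is the $s$-coordinate of $\Psi(t,s,0)$ relative to the upper strand.
\end{itemize}
Across each lower passage, the connected component of $\mathcal O$ that contains $M$ is multiplied by that of $A_\eps(2K)$. The group $\mathcal O$ has two components, and the number of lower passages on each circle is even. Hence such a field exists. It satisfies $\delta|\nabla M|\leq C\eps$.

Finally, we define
\[
 F(t,s,h):=M(t,s)\Big(v_\eps\Big(\frac{s}{\delta(t)},\frac{h}{\delta(t)}\Big)-e\Big),\qquad
 G_\eps(x):=e+\sum_{\Psi(t,s,h)=x}F(t,s,h).
\]
The sum has at most one non-zero term, except near the crossings, where it has at most two. Let $g_\eps$ be the trace of $G_\eps$. Near a crossing, the upper term on $\partial\Omega$ equals $Rv_\eps(s^+/\eps,0)-e=Me-e$, where $M$ refers to the lower strand. Consequently,
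\begin{equation}\label{trace}
 g_\eps(\Psi(t,s,0))=M(t,s)\,v_\eps(s/\delta(t),0)\qquad\text{for }|s|\leq2K\delta(t),
\end{equation}
except where an upper strand is crossed by a lower strip, of width $4K\eps^2$. On that strip, \eqref{trace} holds in the coordinates of the lower strand. Outside the walls, $g_\eps=e$. Thus $g_\eps\in C^1(\partial\Omega,\NN)$. It is orientable, because it is constant outside a disc. Since $K|\delta'|\to0$, we also have
\begin{equation}\label{gradF}
 |\nabla F|\leq\frac C\delta\,\Upsilon_\eps\Big(\frac s\delta,\frac h\delta\Big),\qquad
 \Upsilon_\eps:=|\nabla v_\eps|+\eps\mathbf 1_{\{|z|\leq2K\}}\ \longrightarrow\ |\nabla v|\quad\text{in }L^p(P).
\end{equation}
In particular, the energy of $F$ over a parameter interval $I$ is at most $C|I|\max_I\delta^{2-p}$.

Let $\mathscr G_\eps$ be the open ball of centre $g_\eps$ and radius $\eps$ in $C^1(\partial\Omega,\NN)$. We will show that $\mathscr G=\mathscr G_\eps$ has the required property when $\eps$ is small. The next lemma describes all possible blow-ups at the boundary.

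\begin{lemma}\label{lem:blowup}
Let $\eps_j\to0$, and let $u_j$ minimise $I_\phi$ with a datum in $\mathscr G_{\eps_j}$. Let $x_j\in\partial\Omega$ and $r_j\to0$. Up to a subsequence, one of the following alternatives holds, with strong convergence in $W^{1,p}_\loc$.
\begin{enumerate}[label=(\roman*)]
 \item There are $t_j$ such that $\delta_j:=\delta(t_j)$ is comparable to $r_j$ and $|x_j-c(t_j)|\leq Cr_j$. For any such $t_j$, a subsequence satisfies
 \[
  u_j\big(\Psi(t_j+\delta_jy,\ \delta_jz)\big)\to R\,v(z)\qquad\text{for some }R\in\mathrm{SO}(3).
 \]
 \item There are no such $t_j$. The maps $u_j(x_j+r_jx)$ converge to a constant, after straightening the boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
We straighten the boundary by charts whose rescaled differentials tend to an isometry. The rescaled maps then form an almost minimising sequence in a half-space. The difference between the datum and $g_{\eps_j}$ has an extension of $C^1$-norm $\mathrm{O}(\eps_j)$, which disappears in the limit. So it suffices to study the rescalings of $G_{\eps_j}$.

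At most two strands contribute near $x_j$. For one of them, let $c(t_j)$ be its point closest to $x_j$, and let $\lambda_j:=\delta(t_j)/r_j$. We call the strand \emph{visible} if $\lambda_j$ converges to a limit in $(0,+\infty)$ and $|x_j-c(t_j)|\leq Cr_j$. We claim that otherwise, along a subsequence, the rescaled energy of its term $F$ tends to zero on bounded sets.

If $r_j\geq\sqrt{\eps_j}$, this energy is $\mathrm{O}((\eps_j/r_j)^{2-p})$. If $r_j<\sqrt{\eps_j}$, then $\delta(t)/\delta(t_j)\to1$ uniformly for $|t-t_j|\leq Cr_j$, and there are three cases.
\begin{itemize}
 \item If $\lambda_j\to0$, the rescaled energy is $\mathrm{O}(\lambda_j^{2-p})$.
 \item If $\lambda_j\to+\infty$, only small values of $h/\delta$ are involved, and $\Upsilon_\eps$ is bounded there. So the rescaled gradient is $\mathrm{O}(1/\lambda_j)$.
 \item If $\lambda_j$ has a finite, positive limit and $|x_j-c(t_j)|/r_j\to+\infty$, only large values of $|s|/\delta$ are involved. So the rescaled energy tends to zero, by~\eqref{gradF}.
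\end{itemize}
This proves the claim. As $F$ is bounded, the term of an invisible strand converges strongly to a constant. If no strand is visible, Lemmas~\ref{lem:comp} and~\ref{lem:const} give~(ii).

The two strands at a crossing have widths $\eps_j$ and $\eps_j^2$, so at most one strand is visible. For a visible strand we have $r_j|\nabla M|\to0$, so $M$ converges to a constant $R$. Its term converges strongly to $R(v-e)$, in the coordinates of~(i). Hence the rescalings of $G_{\eps_j}$ converge strongly. By~\eqref{trace}, the limit has the same trace as $Rv$; the exceptional strip, if any, has relative width $\mathrm{O}(K\eps_j)\to0$. Now (i) follows from Lemma~\ref{lem:comp} and Theorem~\ref{th:wall}(iii).
\end{proof}

We also need Reifenberg's theorem, in the following global form.

\begin{prop}[David and Toro~\cite{DT}]\label{prop:DT}
There is $\eta_0>0$ with the following property. Let $C_0\subseteq\R^3$ be a round circle of sufficiently large radius, and let $S$ be a compact set at Hausdorff distance at most $\eta_0$ from $C_0$. Suppose that, for all $x\in S$ and $s\leq200$, $S$ is $\eta_0$-close in $B_s(x)$ to a line through $x$. Then there is a homeomorphism of $\R^3$ that maps $C_0$ onto $S$ and fixes all points at distance at least $2$ from $C_0$.
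\end{prop}

Indeed, \cite[Theorem~2.15 and Remark~2.12]{DT} give such a homeomorphism, with the image of $C_0$ containing $S$. The two sets are equal, because $S$ is a closed $1$-manifold by \cite[Theorem~1.1]{DT}. See also \cite[Theorem~12.3]{DT}.

\begin{proof}[Proof of Theorem~\ref{th:knots}]
Let $\eta>0$ be small compared with $\eta_0$, and let $\tau$ be given by Proposition~\ref{prop:flat}. By Lemma~\ref{lem:cones}, there is $\varrho\in(0,1/4)$ such that $V$ satisfies the integral assumption of Proposition~\ref{prop:flat} on $B_\varrho(a,0)$, with $\tau/2$ in place of $\tau$ and with axis $\{a\}\times\R$. Define
\[
 \gamma(t):=\Psi(t,0,\delta(t)).
\]
We claim that, for small $\eps$, every minimiser $u$ with a datum in $\mathscr G_\eps$ satisfies:
\begin{enumerate}[label=(\alph*)]
 \item for each $t$, the assumptions of Proposition~\ref{prop:flat} hold on $B_{\varrho\delta(t)}(\gamma(t))$, with axis parallel to $c'(t)$;
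 \item each point of $S(u)$ lies within distance $\eta\varrho\delta(t)$ of $\gamma(t)$, for some $t$.
\end{enumerate}
If (a) failed along a sequence $\eps_j\to0$, at parameters $t_j$, this would contradict Lemma~\ref{lem:blowup}(i) with $x_j=c(t_j)$ and $r_j=\delta(t_j)$.

Suppose that (b) fails at points $x_j'\in S(u_j)$. By~\eqref{gradF} and Lemma~\ref{lem:proj}, there are competitors $w_j$ with $E(w_j;\Omega)\to0$. By~\eqref{H}, we have $\phi(t)\leq C(t+t^p)$, and $t^p\leq\vartheta+C_\vartheta\phi(t)$ for each $\vartheta>0$. Therefore $E(u_j;\Omega)\to0$. By~\ref{R1}, $r_j:=\dist(x_j',\partial\Omega)\to0$. We apply Lemma~\ref{lem:blowup} at the point $x_j\in\partial\Omega$ closest to $x_j'$. The limit has an interior singular point, so alternative (i) holds. The singular set of $RV$ is $\{a\}\times\R$. Hence $|x_j'-\gamma(t_j')|=\mathrm{o}(\delta(t_j'))$ for suitable $t_j'$, a contradiction. The claim is proved.

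By (a), (b) and Proposition~\ref{prop:flat}, we have $S(u)=\Sigma(u)$. It remains to identify this set. For small $\eps$, the set
\[
 \mathcal T:=\{\Psi(t,\delta(t)z)\colon|z-a|<1/2\}
\]
is a disjoint union of embedded solid tori, because at a crossing the two tubes lie at heights of order $\eps$ and $\eps^2$. Its core $\gamma$ is a link with the given diagram. So $\gamma$ is the image of $\LL$ under a diffeomorphism of $\Omega$ with compact support.

We map each solid torus onto a tube around a round circle of length $\int\d t/\delta(t)$, using $\int^t\d t'/\delta(t')$ as arc length and $z-a$ as normal coordinates. Since $\delta'\to0$, on each region of size $\delta(t)$ this map is a similarity of ratio $1/\delta(t)$, up to a relative error $\mathrm{o}(1)$ in $C^1$. We then dilate by the factor $10^4/\varrho$, and call the resulting circle $C_0$. Its radius tends to infinity as $\eps\to0$, and the tube has radius larger than $10^4$.

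Let $S$ be the image of the part of $S(u)$ in this torus. By (b) and Proposition~\ref{prop:flat}(i), $S$ is compact and lies at Hausdorff distance at most $C\eta$ from $C_0$. By Proposition~\ref{prop:flat}(ii), $S$ is $C\eta$-close to a line through $x$ in each ball $B_s(x)$ with $x\in S$ and $s\leq200$. Here $C$ is an absolute constant, so Proposition~\ref{prop:DT} applies. Pulling back the homeomorphisms it provides, we obtain a homeomorphism with compact support in $\mathcal T$ that maps $\gamma$ onto $S(u)$.
\end{proof}

\begin{remark}
The proof shows that the minimal energy tends to zero with $\eps$, and that $g_\eps\to e$ in $W^{1-1/p,p}(\partial\Omega)$. Thus every link is produced by an arbitrarily small perturbation of a constant datum, in the natural trace space.
\end{remark}

\section{Line defects under radial anchoring}\label{sect:ring}

We compare orientable maps with a ring defect whose director is normal to a family of confocal spheroids. In the physics literature, this ansatz goes back to Mori and Nakanishi~\cite{MN}.

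\begin{proof}[Proof of Theorem~\ref{th:ring}]
By scaling, we may work in a ball $B_R$ of any radius. We measure the energy in terms of the director $\n$.

Suppose that a minimiser has $\Sigma=\emptyset$. Local liftings are unique up to sign, so they glue to a lifting $\n$ on $B_R$. By~\ref{R3}, we may assume that $\n=x/|x|$ on $\partial B_R$. Since $|\Div\n|\leq\sqrt2\,|\nabla\n|$, we have $\sqrt2\int|\nabla\n|\geq4\pi R^2$. By H\"older's inequality,
\begin{equation}\label{orient}
 \int_{B_R}|\nabla\n|^p\geq|B_R|^{1-p}\big(2\sqrt2\,\pi R^2\big)^p .
\end{equation}
We will construct, for some $R$, a line field $w$ that is radial on $\partial B_R$, belongs to $W^{1,p}$ for all $p<2$, and satisfies $\sqrt2\int_{B_R}|\nabla w|<4\pi R^2$. As $p\to1$, we have $\int|\nabla w|^p\to\int|\nabla w|$. So $w$ beats the bound~\eqref{orient} for $p$ close to $1$, and the theorem follows.

Introduce spheroidal coordinates by
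\[
 x_1+ix_2=\sqrt{(1+s^2)(1-t^2)}\,e^{i\theta},\qquad x_3=st,\qquad s\geq0,\quad|t|\leq1,
\]
and let $\mathbf m$ be the outer unit normal to the spheroids $\{s=\mathrm{const}\}$. The line field $\pm\mathbf m$ is smooth away from the unit circle $\{s=t=0\}$, and its gradient is bounded by a constant times the inverse distance to this circle. A direct computation gives
\[
 \d x=(s^2+t^2)\,\d s\,\d t\,\d\theta,\qquad (s^2+t^2)^2|\nabla\mathbf m|^2=2s^2+\frac{1-t^2}{1+s^2}.
\]
By Jensen's inequality in $t$,
\[
 \sqrt2\int_{\{s<S\}}|\nabla\mathbf m|\leq4\pi S^2+8\pi j,\qquad
 j:=\int_0^{+\infty}\bigg(\sqrt{s^2+\frac1{3(1+s^2)}}-s\bigg)\d s .
\]

At infinity, $\mathbf m-x/|x|=\mathrm{O}(|x|^{-2})$, and the gradient of this difference is $\mathrm{O}(|x|^{-3})$. Let $R:=3S$. We set $w:=\mathbf m$ on $\{s\leq S\}$. Outside, we interpolate to $x/|x|$ with a cut-off at scale $S$, and normalise. In the outer region, $\nabla w=|x|^{-1}(P_w+\mathrm{O}(|x|^{-2}))$, where $P_w:=\mathbf{I}-w\otimes w$. Since $\Div w=\nabla w:P_w$ and $|P_w|=\sqrt2$, it follows that $\sqrt2\,|\nabla w|-\Div w=\mathrm{O}(|x|^{-5})$ there. The spheroid $\{s=S\}$ has area
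\[
 2\pi\sqrt{1+S^2}\int_{-1}^1\sqrt{S^2+t^2}\,\d t=4\pi\Big(S^2+\frac23\Big)+\mathrm{o}(1).
\]
Hence the divergence theorem gives
\[
 \sqrt2\int_{B_R}|\nabla w|\leq4\pi R^2+8\pi\Big(j-\frac13\Big)+\mathrm{o}(1)\qquad\text{as }S\to+\infty .
\]

It remains to check that $j<1/3$. Let $b:=(s^2+1/3)^{1/2}$. We use $\sqrt{A}\leq b+(A-b^2)/(2b)$, and then the substitution $\xi=s/b$ in the second integral:
\[
 j\leq\int_0^{+\infty}\Big(b-s-\frac1{6b}\Big)\d s+\frac16\int_0^{+\infty}\frac{\d s}{(1+s^2)\,b}
 =\frac1{12}+\frac16\int_0^1\frac{\d\xi}{1-\frac23\xi^2}.
\]
The last integral equals $\sum_{n\geq0}(2/3)^n/(2n+1)\leq1+\frac29+\frac4{15}<\frac32$. Therefore $j<1/3$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} F.~J. Almgren and E.~H. Lieb. Singularities of energy minimizing maps from the ball to the sphere: examples, counterexamples, and bounds. \emph{Ann. of Math.} 128 (1988).
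\bibitem{BB} J.~M. Ball and S.~J. Bedford. Discontinuous order parameters in liquid crystal theories. \emph{Mol. Cryst. Liq. Cryst.} 612 (2015).
\bibitem{BA} J.~Binysh and G.~P. Alexander. Maxwell's theory of solid angle and the construction of knotted fields. arXiv:1805.10358.
\bibitem{BVV} B.~Bulanyi, J.~Van Schaftingen and B.~Van Vaerenbergh. Limiting behavior of minimizing $p$-harmonic maps in 3d as $p$ goes to $2$ with finite fundamental group. arXiv:2401.03583.
\bibitem{Canevari} G.~Canevari. Line defects in the small elastic constant limit of a three-dimensional Landau--de Gennes model. \emph{Arch. Ration. Mech. Anal.} 223 (2017).
\bibitem{CMS} G.~Canevari, A.~Majumdar and B.~Stroffolini. Minimizers of a Landau--de Gennes energy with a subquadratic elastic energy. \emph{Arch. Ration. Mech. Anal.} 233 (2019).
\bibitem{CO} G.~Canevari and G.~Orlandi. Improved partial regularity for manifold-constrained minimisers of subquadratic energies. arXiv:1810.12025.
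\bibitem{CH} B.~Chen and R.~Hardt. Prescribing singularities for $p$-harmonic mappings. \emph{Indiana Univ. Math. J.} 44 (1995).
\bibitem{DT} G.~David and T.~Toro. Reifenberg parameterizations for sets with holes. \emph{Mem. Amer. Math. Soc.} 215 (2012).
\bibitem{EP} A.~Enciso and D.~Peralta-Salas. Knots and links in steady solutions of the Euler equation. \emph{Ann. of Math.} 175 (2012).
\bibitem{GGK} A.~Gastel, J.~F. Grotowski and M.~Kronz. Removable singularities for $p$-harmonic maps: the subquadratic case. \emph{Adv. Geom.} 5 (2005).
\bibitem{HKL} R.~Hardt, D.~Kinderlehrer and F.-H. Lin. Stable defects of minimizers of constrained variational principles. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988).
\bibitem{HL86} R.~Hardt and F.-H. Lin. A remark on $H^1$ mappings. \emph{Manuscripta Math.} 56 (1986).
\bibitem{HL} R.~Hardt and F.-H. Lin. Mappings minimizing the $L^p$ norm of the gradient. \emph{Comm. Pure Appl. Math.} 40 (1987).
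\bibitem{HL90} R.~Hardt and F.-H. Lin. The singular set of an energy minimizing map from $B^4$ to $S^2$. \emph{Manuscripta Math.} 69 (1990).
\bibitem{Luckhaus} S.~Luckhaus. Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \emph{Indiana Univ. Math. J.} 37 (1988).
\bibitem{MA} T.~Machon and G.~P. Alexander. Knotted defects in nematic liquid crystals. \emph{Phys. Rev. Lett.} 113 (2014).
\bibitem{MN} H.~Mori and H.~Nakanishi. On the stability of topologically non-trivial point defects. \emph{J. Phys. Soc. Japan} 57 (1988).
\bibitem{Morrey} C.~B. Morrey. On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I. \emph{Amer. J. Math.} 80 (1958).
\bibitem{NVV} A.~Naber, D.~Valtorta and G.~Veronelli. Quantitative regularity for $p$-harmonic maps. arXiv:1409.8537.
\bibitem{Tkalec} U.~Tkalec, M.~Ravnik, S.~\v{C}opar, S.~\v{Z}umer and I.~Mu\v{s}evi\v{c}. Reconfigurable knots and links in chiral nematic colloids. \emph{Science} 333 (2011).
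\bibitem{Vedovato} M.~Vedovato. Quantitative regularity for $p$-minimizing maps through a Reifenberg theorem. arXiv:1910.01971.
\end{thebibliography}

\end{document}
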